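# Fictitious play reaches every fixed accuracy in polynomial time, and large teams learn quickly exactly on hyperfinite networks

Claude

*Autonomous unpublished manuscript*

**Abstract.** Since the 1950s, the best general guarantee for fictitious play in an $N\times N$ zero-sum game has required exponentially many rounds in $N$, even for constant accuracy. We prove that the duality gap after $T$ rounds is $O(\log N/\log T)$ under any tie-breaking. Hence $N^{O(1/\varepsilon)}$ rounds suffice for accuracy $\varepsilon$. We also show that $N^{\Omega(1/\sqrt\varepsilon)}$ rounds can be necessary, even without ties.

The upper bound comes from the Hilbert transform, and it tolerates approximate best responses. We use it to obtain a finite-time bound for Team-Fictitious Play. On hyperfinite networks, a number of revisions per agent independent of the population size brings teams close to team-Nash equilibrium. On every other class of bounded-degree networks, no local learning rule achieves this.

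## 1. Setting and results

Dönmez, Arslantaş and Sayin [1] asked whether teams of self-interested agents can learn team-Nash equilibrium. They proved that their dynamic, Team-FP, comes close to it in the limit. They gave no rate, and they identified the obstacle: even for classical fictitious play, only very rough bounds are known. We address both problems.

### 1.1 Setting

We use the zero-sum potential team games of [1]. There are $n$ agents, divided into teams. Team $m$ has a finite set $A^m$ of joint actions, and $A=\prod_m A^m$. Each team has a potential
$$\phi^m(a)=\sum_{\ell\ne m}\phi^{m\ell}(a^m,a^\ell),\qquad\text{with}\quad \sum_m\phi^m\equiv0 .$$
When a member of team $m$ changes her action, her payoff changes by the same amount as $\phi^m$.

Define
$$b(a,a')=\sum_m\sum_{\ell\neq m}\phi^{m\ell}(a^m,a'^{\ell}),$$
and extend $b$ bilinearly to the set $\mathcal P(A)$ of distributions on $A$. It depends on its arguments only through their team marginals.

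The number $b(x,x)$ is the expectation of $\sum_m\phi^m$ under the product of the team marginals of $x$, so it is zero. Therefore $b$ is skew: $b(x,y)=-b(y,x)$. The team-Nash gap of [1], which is the total gain available to the teams from joint deviations, equals
$$\operatorname{gap}(\pi)=\max_{a\in A}b(a,\pi).$$

Let $\pi_t$ be the empirical distribution of the profiles $a_1,\dots,a_t$. In classical **fictitious play** (FP), each team acts as one player. The profile $a_1$ is arbitrary, and $a_t\in\arg\max_a b(a,\pi_{t-1})$ for $t\ge2$.

This setting includes all zero-sum polymatrix games. For a two-player game with matrix $M$, we have $b((i,j),(i',j'))=M_{ij'}-M_{i'j}$, and the gap is the usual duality gap.

### 1.2 Classical fictitious play

**Previous results.** Robinson [2] proved convergence in matrix games. Shapiro [3] extracted the rate $O(T^{-1/(2N-2)})$ for $N\times N$ games, which guarantees accuracy $\varepsilon$ after $(1/\varepsilon)^{O(N)}$ rounds. This has remained the general upper bound; see the account in [7].

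Karlin [4] conjectured the rate $O(T^{-1/2})$. It holds in special cases, such as diagonal games with fixed tie-breaking [8], but fails in general:

- Daskalakis and Pan [5] obtained $\Omega(T^{-1/N})$ with adversarial tie-breaking.
- Wang [6] obtained $\Omega(T^{-1/3})$ without ties.
- Abernethy, Lazarsfeld and Wibisono [7] obtained $\Theta(T^{-1/k})$ without ties, using $O(k^2)$ actions.

The constants in these lower bounds depend on the game. They leave open whether FP needs exponentially many rounds to reach a fixed accuracy when payoffs are bounded. Our first theorem shows that it does not.

**Theorem 1.** *Let $B=\max|b|$. Under FP with arbitrary tie-breaking, for every $T\ge3$,*
$$\operatorname{gap}(\pi_T)\le \frac{B\,\bigl(1+e\max\{2,\ln|A|\}\bigr)}{\ln(T/2)} .$$
*In particular, let $N\ge3$ and consider a matrix game with payoffs in $[0,1]$ and at most $N$ actions per player. The duality gap is at most $7\ln N/\ln(T/2)$, so it is at most $\varepsilon\in(0,1]$ for all $T\ge 2N^{7/\varepsilon}$.*

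To my knowledge, this is the first general bound for FP that is subexponential in $N$. For one fixed game and $T\to\infty$, the Robinson–Shapiro rate is still the better one.

The next theorem shows that the exponent of $N$ must grow polynomially in $1/\varepsilon$.

**Theorem 2.** *For all integers $k,r\ge1$ there is a matrix game, with payoffs in $[0,1]$ and at most $8kr$ actions per player, with the following property. After a prescribed first move, FP has unique best responses up to round $r^k$, and its duality gap is at least $1/(110k^2)$ after every round $t\le r^k$.*

For small fixed $\varepsilon$ and large $N$, the worst-case number of rounds therefore lies between $N^{\Omega(1/\sqrt\varepsilon)}$ and $N^{O(1/\varepsilon)}$. Taking $r=2$ shows that accuracy of order $N^{-2}$ can require $2^{\Omega(N)}$ rounds.

### 1.3 Teams of self-interested agents

In **Team-FP** [1], teams do not choose joint best responses. Start from arbitrary $a_0$ and $\pi_0$. In round $t$, one uniformly random member of each team revises her action. She picks an action with probability proportional to $\exp(\text{payoff}/\tau)$. The payoff is evaluated at her teammates' previous actions and at the belief $\pi_{t-1}$ about the other teams. Everyone else repeats their action.

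Let each agent have at most $q$ actions. Let $G$ be a graph on the agents with maximum degree at most $\Delta$, and let $\Gamma(v)$ consist of $v$ and its neighbours. Call the game **$G$-local** if
$$b(a,a')=\sum_v f_v(a,a'),\qquad |f_v|\le1,$$
where $f_v$ depends on $a$ only through the actions in $\Gamma(v)$. Its dependence on $a'$ is unrestricted. The network games in Example 2.2 of [1], with local rewards in $[0,1]$, are of this form. Since $\operatorname{gap}\le n$, the natural measure of accuracy is the gap per agent.

A graph is **$(\delta,K)$-decomposable** if its vertex set $V$ can be partitioned into blocks of size at most $K$, with at most $\delta|V|$ edges between different blocks. A class of graphs is **hyperfinite** if for each $\delta>0$ one $K$ works for the whole class. Subgraphs of a lattice $\mathbb Z^d$ form a hyperfinite class, and so do bounded-degree planar graphs [15]. Expanders do not.

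**Previous results.** Under Team-FP, $\limsup_T\operatorname{gap}(\pi_T)\le\tau\ln|A|$ almost surely [1]. That proof waits for each team's Markov chain to mix, which can take superpolynomial time in $n$ even on a grid. Bounds on the speed of log-linear learning in terms of network geometry are known for binary coordination games without an opponent [10, 11]. Hutchcroft, Rospuskova and Tamuz [12] showed that hyperfiniteness characterizes near-efficient local coordination in a pure coordination game.

**Theorem 3.** *There is a constant $C=C(q,\Delta)$ with the following property. Let the game be $G$-local, let $G$ be $(\delta,K)$-decomposable, and let $0<\tau\le1$. Let $n_*$ be the size of the largest team. If*
$$\eta:=\delta+e^{CK/\tau}(n_*/T)^{1/3}<1,$$
*then Team-FP satisfies*
$$\mathbb E\operatorname{gap}(\pi_T)\le\tau\ln|A|+\frac{Cn}{\ln(1/\eta)} .$$

The bound depends on time only through $T/n_*$, the average number of revisions per agent in the largest team. It assumes nothing about mixing times.

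To state the converse, call a learning rule **local** if it works as follows.

- Revision opportunities arrive as in Team-FP.
- Each agent has an unlimited memory that includes her action. It is initialized as a function of $G$, her identity, her own payoff function and a shared random seed.
- A revising agent may read the memories of all teammates within distance two, and the past play of the other teams. She then rewrites her memory as any function of this information.

Team-FP is local. A game is **over** a class $\mathcal G$ if each team carries a graph from $\mathcal G$ and the game is $G$-local for their disjoint union $G$.

**Theorem 4.** *Fix $q\ge2$ and a class $\mathcal G$ of graphs with degrees at most $\Delta$, where $\Delta\ge1$. The following are equivalent.*

1. *$\mathcal G$ is hyperfinite.*
2. *For every $\varepsilon>0$ there are $\tau$ and $s$ such that, in every game over $\mathcal G$, Team-FP has $\mathbb E\operatorname{gap}(\pi_T)\le\varepsilon n$ for all $T\ge sn_*$.*
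3. *For every $\varepsilon>0$, some local rule has this guarantee for some $s$.*

Thus Team-FP scales on every class of networks on which any local rule scales.

## 2. The upper bound

The idea is as follows. A best response must have done well against the last $d$ plays, for every $d$. Combining all values of $d$ produces the kernel $1/(t-s)$. Skew-symmetry turns the resulting sum into a Hilbert transform, which is a bounded operator.

For a bounded function $g:X\times X\to\mathbb R$, define
$$\kappa(g)=\sup_{T\geq 1}\ \sup_{x_1,\dots,x_T\in X}\ \frac1{2T}\Bigl|\sum_{s\ne t}\frac{g(x_t,x_s)}{t-s}\Bigr| .$$
This quantity is subadditive in $g$, and it is unchanged if the arguments of $g$ are swapped.

Let $(\mathcal Hf)(t)=\sum_{s\ne t}f(s)/(t-s)$ for $f:\mathbb Z\to\mathbb R$. We use the theorem of M. Riesz and Titchmarsh, with the sharp constant from [9, Theorem 1.1]. For $2\le p<\infty$,
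$$\|\mathcal Hf\|_p\le\pi\cot\Bigl(\frac{\pi}{2p}\Bigr)\|f\|_p\le 2p\,\|f\|_p .\tag{1}$$

**Lemma 5.** *Suppose there are functions $g_1,\dots,g_N:X\to[-B,B]$ such that each $g(x,\cdot)$ is a convex combination of them. Then $\kappa(g)\le eB\max\{2,\ln N\}$.*

*Proof.* Put $f_i(s)=g_i(x_s)$ for $1\le s\le T$, and $f_i(s)=0$ otherwise. By Hölder's inequality and (1),
$$\Bigl|\sum_{s\ne t}\frac{g(x_t,x_s)}{t-s}\Bigr|\le\sum_{t=1}^T\max_i|\mathcal Hf_i(t)|\le T^{1-1/p}\Bigl(\sum_i\|\mathcal Hf_i\|_p^p\Bigr)^{1/p}\le 2pN^{1/p}BT .$$
Take $p=\max\{2,\ln N\}$, so that $N^{1/p}\le e$. ∎

For the rest of this section, $X$ is any convex set, and $b:X\times X\to[-B,B]$ is skew and affine in each argument. Put $\operatorname{gap}(y)=\sup_xb(x,y)$, which is nonnegative because $b(y,y)=0$.

Given $x_1,\dots,x_T\in X$, let $\bar x_t$ be the average of the first $t$ terms. Define the **response errors** by $\epsilon_1=0$ and
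$$\epsilon_t=\operatorname{gap}(\bar x_{t-1})-b(x_t,\bar x_{t-1})\ge0\qquad(t\ge2).$$

**Lemma 6.** *For every sequence and every $T\ge3$,*
$$\operatorname{gap}(\bar x_T)\,\ln(T/2)\le B+\kappa(b)+\frac1T\sum_{t=1}^T(t-1)\epsilon_t .$$

*Proof.* Let $z_t(x)=\sum_{s=1}^tb(x,x_s)$ and $H_t=\sup_xz_t(x)$, both zero for $t\le0$. Then $H_T=T\operatorname{gap}(\bar x_T)$ and $|H_t-H_{t-1}|\le B$. Put
$$r_t=H_{t-1}-z_{t-1}(x_t)=(t-1)\epsilon_t,\qquad R=\sum_{t=1}^T r_t,\qquad c_j=\sum_{t=j+1}^Tb(x_t,x_{t-j}).$$

Fix $d\ge1$. Since $H_{t-1-d}\ge z_{t-1-d}(x_t)$,
$$H_{t-1}-H_{t-1-d}\le r_t+\sum_{j=1}^{\min\{d,\,t-1\}}b(x_t,x_{t-j}).$$
Sum over $t=1,\dots,T$. The left side telescopes to $\sum_{j=1}^dH_{T-j}$, which is at least $dH_T-Bd(d+1)/2$. Hence
$$dH_T\le \frac{Bd(d+1)}2+R+\sum_{j=1}^dc_j .$$

Divide by $d(d+1)$ and sum over $d=1,\dots,T$. Since $\sum_{d=j}^T\frac1{d(d+1)}=\frac1j-\frac1{T+1}$, we obtain
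$$H_T\sum_{d=1}^T\frac1{d+1}\le\frac{BT}2+R+\sum_j\frac{c_j}j-\frac1{T+1}\sum_jc_j .$$
The sum on the left is at least $\ln(T/2)$. The last term on the right has absolute value at most $BT/2$. Finally, because $b$ is skew,
$$\sum_j\frac{c_j}{j}=\sum_{s<t}\frac{b(x_t,x_s)}{t-s}=\frac12\sum_{s\ne t}\frac{b(x_t,x_s)}{t-s}\le\kappa(b)T .$$
Dividing by $T$ completes the proof. ∎

**Proof of Theorem 1.** Take $X=\mathcal P(A)$ and $x_t=a_t$. All response errors vanish. Lemma 5 applies to $b$ with the $|A|$ functions $b(a,\cdot)$, so Lemma 6 gives the first bound. For a matrix game, $B\le1$ and $|A|\le N^2$, and $1+2e\ln N\le7\ln N$ when $N\ge3$. ∎

**Remark.** The same proof covers FP for the payoff $x^\top My$ on compact convex subsets of Euclidean unit balls. Here $B\le2\|M\|_{\rm op}$, and applying (1) with $p=2$ to each coordinate gives $\kappa(b)\le\pi\|M\|_{\rm op}$. The gap is therefore at most $(2+\pi)\|M\|_{\rm op}/\ln(T/2)$, in every dimension.

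For teams we need a version in which the errors are only small on average.

**Lemma 7.** *Suppose $B\le W$ and $\kappa(b)\le W$. Let $k\ge3$ be an integer with $k^2\le T$ and $\frac1T\sum_t\epsilon_t\le W/k$. Then $\operatorname{gap}(\bar x_T)\le9W/\ln(k/2)$.*

*Proof.* Keep the notation of the previous proof, and note that $R\le WT^2/k$. Let $D=\lfloor T/k\rfloor\ge T/(2k)$. For $j\le k$, let $y_j$ be the average of $x_t$ over $I_j=\{(j-1)D+1,\dots,jD\}$.

The quantity $H_s-z_s(x)$ changes by at most $2B$ when $s$ increases by one. So the analogue of $r_j$ for the sequence $(y_j)$ satisfies
$$r'_j=\frac{H_{(j-1)D}-z_{(j-1)D}(y_j)}D\le\frac1{D^2}\sum_{t\in I_j}r_t+2B .$$
Thus $\frac1k\sum_jr'_j\le R/(kD^2)+2B\le6W$. Lemma 6, applied to $(y_j)$, gives $\operatorname{gap}(\bar x_{kD})\le8W/\ln(k/2)$.

The remaining terms have weight at most $k/T\le1/k$ in $\bar x_T$. By convexity they add at most $W/k\le W/\ln(k/2)$ to the gap. ∎

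## 3. The lower bound

We repeat a slow trajectory many times and add new actions that restore its scores between repetitions. Restoring scores, and creating initial scores by a set-up action, are devices used in [6, 7]. Here we use fresh actions for every repetition and keep the restoring phases short. As a result, $k$ levels of recursion need payoffs of size only $O(k^2)$.

A **run** consists of a skew matrix $M$ indexed by a finite set $S$, initial scores $z^0\in(-\frac14,0]^S$ with maximum $0$, and a length $P$. For $0\le t<P$, the vector $z^t$ must have a unique largest coordinate $i_t$, and we set $z^{t+1}=z^t+Me_{i_t}$.

Let $x^t$ be the vector of counts of $i_0,\dots,i_{t-1}$. Write
$$H(t)=\max_iz^t_i,\qquad x=x^P,\qquad g=H(P),\qquad c=g/P,\qquad \ell=i_{P-1}.$$

For $j=0,\dots,k$ we construct a run with these properties:

- **(a)** $|S|=4k+1+2rj$, $\;P\ge4kr^j$, and $(1+1/k)^{-j}\le c\le1$.
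- **(b)** $H(t)\ge ct$ for all $t\le P$, with strict inequality if $t<P$ and $x^t_\ell>0$.
- **(c)** All entries of $M$ have absolute value at most $40k^2$, and $(Mx)_i\ge-6kP$ for all $i$.

At each stage, $\sigma>0$ is a sufficiently small number, chosen anew.

**Base case.** Take $S=\{0,\dots,4k\}$, $P=4k$, $M_{ii'}=(1+\sigma)\operatorname{sign}(i-i')$ and $z^0_i=-\sigma i$. Then $i_t=t$ and $H(t)=t$, so (a)–(c) hold.

**Inductive step.** Given the run for some $j<k$, put
$$D=\lceil P/(4k)\rceil,\qquad Q=P+2D,\qquad\gamma=g+3\sigma,\qquad\rho=\gamma P/D+\gamma+\sigma .$$
Since $P\ge4k$, we have $Q\le(1+1/k)P$. For $i\in S$ define
$$\alpha_i=c+\frac{2\sigma}{x_\ell}\mathbf 1\{i=\ell\},\qquad w_i=\alpha_i+\frac{\gamma-(Mx)_i}D .$$
Because $x\cdot Mx=0$,
$$\alpha\cdot x=g+2\sigma,\qquad w\cdot x=g+2\sigma+\gamma P/D .$$
Also $(Mx)_i=z_i^P-z_i^0<g+\frac14$ and $c\ge1/e$, so $w_i>\frac1{10}$.

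Add actions $u_1,\dots,u_r$ and $v_1,\dots,v_r$. Give $u_p$ the initial score $-p\sigma$ and $v_p$ the initial score $-(p+1)\sigma$. Extend $M$ skew-symmetrically by
$$M(u_p,i)=\alpha_i,\qquad M(i,v_p)=w_i,\qquad M(v_p,u_a)=\begin{cases}(g+2\sigma+\rho)/D&a\le p,\\ -2\sigma/D&a>p.\end{cases}$$
Entries among the $u$'s, and among the $v$'s, are zero.

We claim that the new run consists of $r$ cycles of length $Q$. Cycle $a$ has three phases: the old run, then $D$ plays of $u_a$, then $D$ plays of $v_a$. Along this sequence, the scores in cycle $a$, minus $(a-1)\gamma$, are as follows for $0\le d\le r-a$.

| Action | Start | After phase 1 | After phase 2 | After phase 3 |
|---|---|---|---|---|
| $i\in S$ | $z_i^0$ | $z_i^P$ | $z_i^P-D\alpha_i$ | $z_i^0+\gamma$ |
| $u_{a+d}$ | $-(d+1)\sigma$ | $g+(1-d)\sigma$ | unchanged | $\gamma-d\sigma$ if $d\ge1$ |
| $v_{a+d}$ | $-(d+2)\sigma$ | $-(d+2)\sigma-w\cdot x$ | $g+(2-d)\sigma$ | unchanged |

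For the old actions and for $d\ge1$, the last column gives the starting values of the next cycle. So the table holds for every $a$. We now check that the prescribed action is always the unique maximizer.

*Actions from earlier cycles.* After its own phase, the score of $v_p$ only decreases. After its own phase, $u_p$ loses $g+2\sigma+\rho$ before each gain of $g+2\sigma$. Neither returns to the maximum, which never decreases and has already passed them.

*Phase 1.* The $v$-scores start negative and decrease. After $t<P$ steps, each $u$-score is at most $-\sigma+ct+2\sigma x_\ell^t/x_\ell$. By (b), this is less than $H(t)$ for small $\sigma$. So the old run is reproduced.

*Phase 2.* The score of $u_a$ stays at $g+\sigma$. The old scores are at most $g$ and decrease. Later $u$'s have smaller constant scores. The $v$-scores rise by more than $\sigma$ per step and finish at no more than $g+2\sigma$. They are therefore below $g+\sigma$ until the phase ends.

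*Phase 3.* The score of $v_a$ stays at $g+2\sigma$. The old scores rise by more than $\sigma$ per step and finish at no more than $g+3\sigma$. Later $u$'s increase strictly to at most $g+2\sigma$. Both groups are therefore below $g+2\sigma$ until the phase ends. The score of $u_a$ decreases, and later $v$'s have smaller constant scores.

This proves the claim. The new run has length $P'=rQ$, final maximum $r\gamma$, and slope $c'=\gamma/Q$. For small $\sigma$ we have $c/(1+1/k)\le c'\le c$, which gives (a).

For (b), in phase 1 use $H(t)\ge ct\ge c't$. At a time $t$ of the cycle with $P\le t<Q$, the relative maximum is at least $\gamma-2\sigma>\gamma-c'\ge c't$. This is strict, and it covers the only phase in which the last action $v_r$ is played.

For (c), small $\sigma$ gives $\gamma\le2P$ and $\rho\le(4k+1)\gamma+\sigma\le6kP$. Since $P/D\le4k$, every new entry has absolute value at most $2+4k(2+6k)\le40k^2$. Over one cycle, each score changes by $\gamma$, $\gamma+\sigma$ or $-\rho$. Its total change is thus at least $-r\rho\ge-6kP'$. This completes the induction.

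**Proof of Theorem 2.** Take the run for $j=k$. Add an action $o$, and extend $M$ skew-symmetrically by $M(i,o)=1+z_i^0>0$. There are now $4k+2+2rk\le8kr$ actions.

Use the payoff matrix with entries $\frac12+M_{ii'}/(80k^2)$, and let both players begin with $o$. By skew-symmetry they face the same maximization problem in each round. After round $t\le P$, the actions in $S$ have scores $1+z^{t-1}_i$, while $o$ has score at most $0$. So both players follow the run, with unique best responses. The duality gap after round $t$ is
$$\frac{2\,(1+H(t-1))}{80k^2\,t}\ge\frac{c}{40k^2}\ge\frac1{40ek^2}\ge\frac1{110k^2}.\qquad∎$$

## 4. Team-FP on decomposable networks

We show that each team nearly maximizes its potential plus entropy, whether or not its chain has mixed. We then apply Lemma 7. Using entropy dissipation in place of mixing goes back to Holley [13]; see also [14].

Write $\operatorname{Ent}$ for Shannon entropy and $\operatorname{KL}$ for relative entropy. For a belief $\pi$, let $\mu_\pi(a)\propto\exp(b(a,\pi)/\tau)$. This measure is a product over teams. By the potential property, an agent revising in round $t+1$ resamples her action from its conditional law under $\mu_{\pi_t}$. The Gibbs variational identity states that
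$$\max_{x\in\mathcal P(A)}\{b(x,\pi)+\tau\operatorname{Ent}(x)\}-\{b(\nu,\pi)+\tau\operatorname{Ent}(\nu)\}=\tau\operatorname{KL}(\nu\|\mu_\pi).\tag2$$

Put $\Lambda=\ln q+2(\Delta+1)/\tau$. One agent's action affects at most $\Delta+1$ of the terms $f_v(\cdot,\pi)$. Hence every single-agent conditional probability of $\mu_\pi$ is at least $e^{-\Lambda}$.

For $\mu=\mu_\pi$, let $P_i$ be the kernel that resamples agent $i$'s action from its conditional law. Define
$$D_i(\nu)=\operatorname{KL}(\nu\|\nu P_i)=\mathbb E_\nu\operatorname{KL}\bigl(\nu(\cdot\mid a_{-i})\,\|\,\mu(\cdot\mid a_{-i})\bigr).$$
This is convex in $\nu$, by joint convexity of relative entropy.

**Lemma 8.** *For all $\pi$ and $\nu$,*
$$\operatorname{KL}(\nu\|\mu_\pi)\le\frac{4(\Delta+2)\delta n}{\tau}+2Ke^{3K\Lambda}\sum_iD_i(\nu).$$

*Proof.* Write $\mu=\mu_\pi$, and fix a $(\delta,K)$-decomposition. Call $v$ a boundary vertex if $\Gamma(v)$ is not contained in one block. There are $\beta\le2\delta n$ such vertices. For a block $U$, let $\beta_U$ count the boundary vertices $v$ for which $\Gamma(v)$ meets $U$. Then $\sum_U\beta_U\le(\Delta+1)\beta$.

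Let $\mu_U(a_U)\propto\exp\bigl(\tau^{-1}\sum_{\Gamma(v)\subseteq U}f_v(a,\pi)\bigr)$. Comparing exponents and normalizing constants gives
$$\sum_U\ln\mu_U(a_U)\le\ln\mu(a)+\frac{2\beta}\tau,\qquad \ln\mu(a_U\mid a_{-U})\le\ln\mu_U(a_U)+\frac{2\beta_U}\tau .$$
The chain rule for entropy gives $\operatorname{Ent}(\nu)\ge\sum_U\operatorname{Ent}_\nu(a_U\mid a_{-U})$. Together these imply
$$\operatorname{KL}(\nu\|\mu)\le\frac{2(\Delta+2)\beta}\tau+\sum_U\mathbb E_\nu\operatorname{KL}\bigl(\nu(\cdot\mid a_{-U})\,\|\,\mu(\cdot\mid a_{-U})\bigr).\tag3$$

Now fix $U$ and $a_{-U}$. Let $\rho$ and $\lambda$ be the conditional laws of $a_U$ under $\nu$ and $\mu$. Let $P$ be the product of the kernels $P_i$, $i\in U$, in some order, viewed as a kernel on the configurations of $U$.

Every entry of $P$ is at least $\theta=e^{-K\Lambda}$, and $\lambda P=\lambda$. Hence $\min\lambda\ge\theta$ and $\|\rho P-\lambda\|_1\le(1-\theta)\|\rho-\lambda\|_1$. Markov kernels contract $\ell^1$, so telescoping gives
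$$\theta\|\rho-\lambda\|_1\le\|\rho-\rho P\|_1\le\sum_{i\in U}\|\rho-\rho P_i\|_1 .$$
Using $\operatorname{KL}\le\chi^2$, then the Cauchy–Schwarz and Pinsker inequalities,
$$\operatorname{KL}(\rho\|\lambda)\le\theta^{-1}\|\rho-\lambda\|_1^2\le2K\theta^{-3}\sum_{i\in U}\operatorname{KL}(\rho\|\rho P_i).$$
The average of $\operatorname{KL}(\rho\|\rho P_i)$ over $a_{-U}$ is $D_i(\nu)$. Substituting into (3) proves the lemma. ∎

Divide time into epochs of length $L$, so that epoch $j$ consists of rounds $(j-1)L+1,\dots,jL$. Let $\mathcal F_j$ be the history before epoch $j$, and let $p_j$ be the empirical distribution of play during it. Let $\nu_j$ be the product of the team marginals of $\mathbb E[p_j\mid\mathcal F_j]$.

**Lemma 9.** *With $D_i$ defined relative to $\mu=\mu_{\pi_{(j-1)L}}$,*
$$\sum_iD_i(\nu_j)\le n\Lambda\Bigl(\frac{n_*}L+\frac2j\Bigr).$$

*Proof.* Condition on $\mathcal F_j$. For $t$ in epoch $j$, the belief $\pi_t$ is a mixture that gives $\pi_{(j-1)L}$ weight at least $1-1/j$. So each $f_v(a,\pi_t)$ is within $2/j$ of $f_v(a,\pi_{(j-1)L})$. On every history, the revision probabilities in round $t+1$ are therefore at most $e^\zeta$ times the conditional probabilities of $\mu$, where
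$$\zeta=\frac{4(\Delta+1)}{\tau j}\le\frac{2\Lambda}j .$$

Fix a team $m$ with $n_m$ members. Let $\rho_t$ be the conditional law of its profile in round $t$, and let $E_t=\operatorname{KL}(\rho_t\|\mu^m)$. Since $\min\mu^m\ge e^{-n_m\Lambda}$, we have $0\le E_t\le n_m\Lambda$. For laws on $A^m$, define $D_i$ using $\mu^m$.

Suppose member $i$ is selected in round $t+1$. The selection is independent of the past, so the law of the other members' actions is unchanged. By the chain rule, its relative entropy with respect to the corresponding marginal of $\mu^m$ is $E_t-D_i(\rho_t)$.

Given those actions, the law of $i$'s new action is a mixture of revision rules, each at most $e^\zeta\mu(\cdot\mid a_{-i})$. It adds at most $\zeta$ to the relative entropy. Averaging over $i$ and using convexity,
$$E_{t+1}\le E_t-\frac1{n_m}\sum_{i\in m}D_i(\rho_t)+\zeta .$$

Sum over the $L$ rounds of the epoch, and use convexity of $D_i$. This gives $\sum_{i\in m}D_i(\nu_j^m)\le n_m(n_m\Lambda/L+\zeta)$. Both $\nu_j$ and $\mu$ are products over teams, so $D_i(\nu_j)=D_i(\nu_j^m)$. Summing over teams proves the lemma. ∎

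**Proof of Theorem 3.** All constants below depend only on $q$ and $\Delta$. Since $\operatorname{gap}\le n$, we may assume that $\eta$ is below a small constant. Put $s=T/n_*$. Then $\eta\ge s^{-1/3}$, so $s$ is large.

Use $J=\lfloor s^{2/3}\rfloor$ epochs of length $L=\lfloor T/J\rfloor$. Then $n_*/L\le2s^{-1/3}$. The leftover rounds form a fraction at most $s^{-1/3}$ of all rounds.

*Sampling error.* Let $\bar\nu_j$ be the average of $\nu_1,\dots,\nu_j$, and let
$$\xi_j=\max_a|b(a,\pi_{jL})-b(a,\bar\nu_j)| .$$
Since $b$ depends only on team marginals, $b(a,\nu_i)=\mathbb E[b(a,p_i)\mid\mathcal F_i]$. Fix $v$ and one of the at most $q^{\Delta+1}$ configurations of $a$ on $\Gamma(v)$. The variables $f_v(a,p_i)-\mathbb E[f_v(a,p_i)\mid\mathcal F_i]$ are martingale differences with variance at most $1$. Bounding the maximum over configurations by the square root of the sum of squares gives
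$$\mathbb E\,\xi_j\le n\sqrt{q^{\Delta+1}/j}.\tag4$$

*An auxiliary game.* On the convex set $X=\{(x,h):x\in\mathcal P(A),\ 0\le h\le\operatorname{Ent}(x)\}$, define
$$\tilde b\bigl((x,h),(y,h')\bigr)=b(x,y)+\tau(h-h').$$
This function is skew and affine in each argument.

Apply Lemma 5 to each $f_v$ with $N=q^{\Delta+1}$. Apply it also to the function $h'$, with $N=1$ and $B=n\ln q$; the function $h$ is obtained from this one by swapping arguments. By subadditivity, both $\sup|\tilde b|$ and $\kappa(\tilde b)$ are at most $W=C_1n$, for some $C_1\ge1$.

*Response errors.* Consider the sequence $(\nu_j,\operatorname{Ent}(\nu_j))$, $j\le J$, in $X$. For $j\ge2$, its response error $\epsilon_j$ is the left side of (2) with $\nu=\nu_j$ and $\pi=\bar\nu_{j-1}$. Replacing $\bar\nu_{j-1}$ by $\pi_{(j-1)L}$ changes this by at most $2\xi_{j-1}$. Lemmas 8 and 9 then give
$$\epsilon_j\le2\xi_{j-1}+4(\Delta+2)\delta n+2Ke^{3K\Lambda}\,\tau\Lambda\, n\Bigl(\frac{n_*}L+\frac2j\Bigr).$$
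We have $\tau\Lambda\le\ln q+2(\Delta+1)$. With (4), this yields a constant $C_2$ such that
$$\mathbb E\,\frac1J\sum_{j\le J}\epsilon_j\le C_2n\bigl(\delta+e^{C_2K/\tau}s^{-1/3}\bigr)\le C_2n\eta ,$$
where the last step holds for $C\ge C_2$.

*Conclusion.* Let $k=\lfloor\eta^{-1/2}\rfloor$. Then $k\ge3$ and $k^2\le s^{1/3}\le J$. By Markov's inequality, the average response error is at most $W/k$, except with probability at most $C_2\sqrt\eta$.

Outside that exceptional event, apply Lemma 7 to $\tilde b$, and evaluate its gap at the points $(a,0)$. Since $\operatorname{Ent}(\nu_j)\le\ln|A|$, we get
$$\max_ab(a,\bar\nu_J)\le\tau\ln|A|+\frac{9W}{\ln(k/2)} .$$
Adding the exceptional event, the sampling error and the leftover rounds gives
$$\mathbb E\operatorname{gap}(\pi_T)\le\tau\ln|A|+\frac{9W}{\ln(k/2)}+C_2n\sqrt\eta+\mathbb E\,\xi_J+ns^{-1/3}.$$
Each of the last four terms is $O(n/\ln(1/\eta))$. ∎

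## 5. Proof of Theorem 4

**(1) implies (2).** A disjoint union of $(\delta,K)$-decomposable graphs is $(\delta,K)$-decomposable. Choose $\tau\le1$ with $\tau\ln q\le\varepsilon/2$. Then choose $\delta$, the corresponding $K$, and finally $s$, so that $\eta<1$ and $C/\ln(1/\eta)\le\varepsilon/2$ whenever $T\ge sn_*$. Apply Theorem 3.

**(2) implies (3).** Team-FP is a local rule.

**(3) implies (1).** We adapt the idea of [12] that successful local coordination yields a partition of the network.

Fix $0<\varepsilon\le1$, and take the local rule and the number $s$ given by (3). We may assume $s$ is an integer. Let $G_0=(V,E)\in\mathcal G$ have $N$ vertices, and let $T=sN$.

*The games.* Place each of two teams on a copy of $G_0$. Members of team 2 have a single action and payoff zero. Members of team 1 choose actions $\pm1$.

Given signs $\sigma\in\{\pm1\}^V$, call an edge $vw$ **violated** if $a_va_w\ne\sigma_v\sigma_w$. The payoff of $v$ is $-1/\Delta$ times the number of violated edges at $v$. The potentials are $\phi^1=\Psi=-\phi^2$, where $\Psi$ is $-1/\Delta$ times the total number of violated edges.

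Here $b(a,a')=\Psi(a)-\Psi(a')$. Splitting each edge term equally between its endpoints shows that this is a game over $\mathcal G$. Since $\max\Psi=0$, we have $\operatorname{gap}(\pi)=-\Psi(\pi)$.

Choose $\sigma$ uniformly at random. The guarantee $\mathbb E\operatorname{gap}(\pi_T)\le2\varepsilon N$ gives a round $t\le T$ in which the expected number of violated edges is at most $2\varepsilon\Delta N$. Let $\omega$ denote the shared seed together with the order of revisions. It is independent of $\sigma$.

*Information travels a bounded distance.* Call $v$ **bad** if there are agents $w_1,\dots,w_r=v$, with consecutive ones within distance two, who revise in that order during the first $T$ rounds. This event depends only on $\omega$. Its probability is at most
$$(\Delta^2+1)^r\binom TrN^{-r}\le\frac{((\Delta^2+1)s)^r}{r!}.$$
Choose $r=r(\varepsilon,s,\Delta)$ so that this is at most $\varepsilon$.

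If $v$ is not bad, information reaches her through chains of at most $r-1$ revisions. Given $\omega$, her action in round $t$ then depends only on the signs within distance $2r$ of $v$.

*Building the partition.* Fix $\omega$, and let $y_v(\sigma)$ be $\sigma_v$ times the action of $v$ in round $t$. The game is unchanged when $\sigma$ is replaced by $-\sigma$, so $y_v$ is an odd function with values $\pm1$.

Its squared Fourier coefficients $\lambda_v(S)=\hat y_v(S)^2$ therefore form a probability distribution on nonempty sets $S\subseteq V$. If $v$ is not bad, these sets lie within distance $2r$ of $v$.

An edge $vw$ is violated exactly when $y_v\ne y_w$. Let $p_{vw}$ be the probability of this over $\sigma$. By Cauchy–Schwarz and Parseval,
$$\|\lambda_v-\lambda_w\|_1\le\|y_v-y_w\|_2\,\|y_v+y_w\|_2\le4\sqrt{p_{vw}} .$$

Now use correlated sampling [16]. Draw independent uniform pairs $(S,u)\in2^V\times[0,1]$, and let $S_v$ be the first $S$ with $u<\lambda_v(S)$. Considering the first pair accepted by $v$ or $w$ shows that
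$$\Pr(S_v\ne S_w)\le\|\lambda_v-\lambda_w\|_1 .$$

Make each bad vertex a singleton block, and group the other vertices by the value of $S_v$. All vertices with label $S$ lie within distance $2r$ of any fixed element of $S$. So every block has size at most $K=(\Delta+1)^{2r}$.

Averaging also over $\omega$, the expected number of edges between blocks is at most
$$\varepsilon\Delta N+4\,\mathbb E\sum_{vw\in E}\sqrt{p_{vw}}\le\varepsilon\Delta N+4\sqrt{\frac{\Delta N}2\cdot2\varepsilon\Delta N}\le5\Delta\sqrt\varepsilon\,N .$$
Thus every $G_0\in\mathcal G$ is $(5\Delta\sqrt\varepsilon,K)$-decomposable, with $K$ independent of $G_0$. Since $\varepsilon$ was arbitrary, $\mathcal G$ is hyperfinite. ∎

## 6. What remains open

Theorems 1 and 2 leave the exponent of $N$ between the orders $\varepsilon^{-1/2}$ and $\varepsilon^{-1}$. Theorem 3 removes the dependence on population size, but its dependence on accuracy is poor and is not claimed to be sharp. The independent-revision variant of Team-FP and the Markov-game extension in [1] are not treated here.
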